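\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conj}{Conjecture}

\def\F{\mathbb F}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cM{\mathcal M}
\def\e{\mathbf e}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\ini}{in}

\title{\bf On complete exponential sums and the growth of Hua's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the complete exponential sums
$$
S(f,q):=\sum_{x\bmod q}\e(f(x)/q),
$$
Hua's constant $H(n)$ is the least number such that
$|S(f,q)|\le H(n)\,q^{1-1/n}$ for every modulus $q$ and every primitive
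polynomial $f$ of degree at most $n$. The corresponding constant for monomials
is bounded, but $H(n)\ge n/e$, and the upper bound $e^{n+o(n)}$ of
Stechkin~(1977) has been improved only in its secondary term. We prove that
$$
H(n)\le\exp\bigl(O((\log n)^4)\bigr).
$$
The proof rests on a new estimate for prime moduli in the range where the
Weil bound is trivial: there is an absolute constant $c>0$ such that
$$
|S(f,p)|\le p\left(1-\frac{c\,p}{n^2(\log p)^3}\right)
$$
for every $f\in\F_p[X]$ whose degree $n$ satisfies
$p^{1/2}\le n\le c\,p/(\log p)^3$.
\end{abstract}

\section{Introduction}

We are concerned with the complete exponential sums
$$
S(f,q):=\sum_{x\bmod q}\e(f(x)/q)\qquad(f\in\Z[X],~q\ge1),
$$
where $\e(t):=\exp(2\pi it)$. Call $f$ \emph{primitive} modulo $q$ if, for
every prime $p\mid q$, its reduction in $\F_p[X]$ has positive degree. Put
$$
H_n(q):=\max_f\frac{|S(f,q)|}{q^{1-1/n}},\qquad H(n):=\sup_{q\ge1}H_n(q),
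$$
the maximum being taken over the primitive polynomials of degree at most $n$.
The exponent $1-1/n$ goes back to Mordell~\cite{Mor} and Hua~\cite{Hua}, and it
cannot be lowered. We refer to $H(n)$ as \emph{Hua's constant}.

If only the monomials $aX^n$ are allowed, one obtains a smaller number $A(n)$,
which is well understood. Its boundedness was conjectured by
Stechkin~\cite{Ste1} and established by Shparlinski~\cite{Shp}, and Banks and
Shparlinski~\cite{BS} found that $\max_nA(n)=A(6)=4.709236\ldots$.

Much less has been known about $H(n)$. The choice $f=X(X-1)\cdots(X-n+1)$ and
$q=n!$ gives $S(f,q)=q$, so that
\begin{equation}\label{eq:lower}
H(n)\ge(n!)^{1/n}\ge n/e.
\end{equation}
As for upper bounds, Nechaev~\cite{Nec} obtained $H(n)\le\exp(5n^2/\log n)$,
Chen~\cite{Chen} obtained $H(n)\le\exp(O(n))$, and Stechkin~\cite{Ste2} proved
that
\begin{equation}\label{eq:Ste}
H(n)\le\exp\bigl(n+O(n/\log n)\bigr).
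\end{equation}
Later work has dealt with explicit constants and with the secondary term. For
instance, Cochrane~\cite{Coch} shows that $H(n)\le\exp(n+O((\log n)^2))$ under
the Riemann Hypothesis. Our main result shows that the truth is much closer
to~\eqref{eq:lower} than to~\eqref{eq:Ste}.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_1$ such that
$$
H(n)\le\exp\bigl(c_1(\log n)^4\bigr)\qquad(n\ge3).
$$
Moreover, if every prime factor of $q$ exceeds $c_1n(\log n)^4$, then
$$
|S(f,q)|\le q^{1-1/n}
$$
for every polynomial $f$ of degree at most $n$ that is primitive modulo $q$.
\end{theorem}

The second assertion was known with the threshold $(n-1)^{2n/(n-2)}\sim n^2$
(see~\cite{Chen,Nec}). We show in \S\ref{sec:further} that no threshold of
order smaller than $n$ is possible.

The obstacle behind~\eqref{eq:Ste} lies with prime moduli. The bound
$|S(f,p)|\le(n-1)p^{1/2}$ of Weil~\cite{Weil} is trivial for $p\le(n-1)^2$. Each
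such prime may therefore contribute a factor $p^{1/n}$, and the product of
these factors is $e^{n+o(n)}$. To discard a prime, one has to save a proportion
$(\log p)/n$ of the trivial bound. For monomials this is achieved by the
estimates of~\cite{Shp,HBK}. There are also estimates for polynomials with few
terms~\cite{Bour,CPR}, but they deteriorate as the number of terms grows. For
an arbitrary polynomial, the fact that no value is taken more than $n$ times
saves only a proportion of order $n^{-2}$; see~\cite[Theorem~5.1]{CKOSW}. We
deduce Theorem~\ref{thm:main} from the following estimate.

\begin{theorem}\label{thm:prime}
There is an absolute constant $c_2>0$ with the following property. If $p$ is
prime, $n\le c_2\,p/(\log p)^3$, and $f\in\F_p[X]$ satisfies
$1\le\deg f\le n$, then
$$
|S(f,p)|\le(1-\delta)\,p,\qquad\text{where}\quad
\delta:=\min\left\{\frac12,\frac{c_2\,p}{n^2(\log p)^3}\right\}.
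$$
\end{theorem}

We now outline the proof. If $|S(f,p)|=(1-\eps)p$, then for suitable
polynomials $g_i$, every member of the family
$$
\sum_{i=1}^kf\bigl(g_i(X)+\alpha_iX+s_i\bigr)\qquad(\alpha_i,s_i\in\F_p)
$$
takes half of its values in one fixed interval of length about $p\sqrt{k\eps}$
(Lemma~\ref{lem:random}). By the method of Stepanov~\cite{Step} we show that
this length must exceed $p/100$ when $k$ is about $n^2(\log p)^3/p$
(Proposition~\ref{prop:main}).

Our auxiliary polynomial contains the unknown Taylor coefficients of a member
of the family. This device, together with the backward Taylor expansion and the
weighting of the $j$-th coefficient by $j$, comes from the ``hidden
derivatives'' introduced in coding theory by Brakensiek, Chen, Putterman, Zhang
and Zheng~\cite{BCPZZ}; see also Jeronimo~\cite{Jer} and the related polynomial
method of Lewko~\cite{Lew}. The plan of forcing an auxiliary polynomial to
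vanish identically on a grid of parameters, and then showing that it cannot, is
used for multiplicative characters by A.~Cochrane~\cite{ACoch},
following~\cite{CCS}.

The new point is the way in which the Taylor coefficients are handled. Ignoring
logarithms, about $n$ of them are needed. To treat them all as independent
variables requires about $n$ summands, which is too many to give any
improvement of~\eqref{eq:Ste}. To treat them all as polynomials in the
parameters requires degree about $n^2$ in each parameter, which exceeds $p$. We
treat only the first $r$ as independent variables. The degree in each parameter
then drops to about $n^2/r$, and we may take $r$ to be about $n^2/p$.

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:prime}}

\subsection{Preliminary results}

Throughout, $p$ is a prime, $\|t\|$ is the distance from $t$ to the nearest
integer, and all implied constants are absolute.

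The first lemma turns one large sum into a large family of polynomials with
concentrated values. It is essential for us that the conclusion holds for
\emph{every} choice of the $h_i$.

\begin{lemma}\label{lem:random}
Let $f\in\F_p[X]$ with $|S(f,p)|=(1-\eps)p$. Let $K$ be an even integer with
$16\log p\le K\le p$, and put $\gamma:=4\eps+6K/p$. Let $I$ be a set of $k\le p$
indices, and for $i\in I$ let $\cH_i\subset\F_p[X]$ have at most $p^2$ elements.
Then there are $\vartheta\in\R$ and polynomials $u_i\in\F_p[X]$ of degree less
than $K$ such that, for every choice of $h_i\in\cH_i$, the inequality
$$
\biggl\|\frac1p\sum_{i\in I}f\bigl(u_i(x)+h_i(x)\bigr)-\vartheta\biggr\|
\le\sqrt{k\gamma}
$$
holds for at least $p/2$ elements $x\in\F_p$.
\end{lemma}

\begin{proof}
Write $\langle\Pi\rangle:=p^{-1}\sum_{x\in\F_p}\Pi(x)$. Choose $\theta\in\R$ so
that $\psi(z):=\e(f(z)/p-\theta)$ has $\langle\psi\rangle=1-\eps$.

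Fix a function $\Pi$ of modulus one on $\F_p$ and a polynomial $h$. Let $u$ be a
uniformly random polynomial of degree less than $K$. We claim that
\begin{equation}\label{eq:step}
\Re\bigl\langle\Pi\cdot\psi(u+h)\bigr\rangle\ge\Re\langle\Pi\rangle-\gamma
\end{equation}
with probability at least $1-e^{-K}$. Indeed, the left side equals
$(1-\eps)\Re\langle\Pi\rangle+W/p$, where
$$
W:=\sum_{x\in\F_p}Z_x,\qquad
Z_x:=\Re\Bigl(\Pi(x)\bigl(\psi(u(x)+h(x))-1+\eps\bigr)\Bigr).
$$
Here $\E Z_x=0$, $|Z_x|\le2$ and $\E Z_x^2\le2\eps$. Any $K$ of the $Z_x$ are
independent, so in estimating $\E W^K$ we may suppose that all of them are. The
inequality $e^t\le1+t+t^2$ for $|t|\le1$ then gives
$\E e^{|W|/2}\le2e^{p\eps/2}$. Hence $U:=\frac12\max\{|W|-p\eps,0\}$ satisfies
$\E(e^U-1)\le2$, and so $\E U^K\le2\cdot K!\le K^K$. It follows that
$(\E W^K)^{1/K}\le p\eps+2K$. By Markov's inequality, $|W|\le e(p\eps+2K)$ with
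probability at least $1-e^{-K}$, and this implies~\eqref{eq:step}.

Now choose the $u_i$ independently at random, and fix an ordering of $I$. Given
a nonempty set $J\subseteq I$ and polynomials $h_i\in\cH_i$ for $i\in J$, run the
following procedure. Start with $\Pi=1$ and examine the indices $i\in J$ in
order. If~\eqref{eq:step} holds with $u=u_i$ and $h=h_i$, accept $i$ and multiply
$\Pi$ by $\psi(u_i+h_i)$. Otherwise reject $i$.

Conditionally on the earlier steps, each index is rejected with probability at
most $e^{-K}$. Thus more than $|J|/4$ indices are rejected with probability at
most $2^{|J|}e^{-K|J|/4}\le(2p^{-4})^{|J|}$. The sum of this bound over all $J$
and all $(h_i)_{i\in J}$ is at most $(1+2p^{-2})^k-1<1$. We may therefore fix
the $u_i$ so that no run rejects more than a quarter of its indices.

Given $(h_i)_{i\in I}$, run the procedure on $I$, then on the set of rejected
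indices, and so on. This factors $\Pi:=\prod_{i\in I}\psi(u_i+h_i)$ as
$\Pi_0\Pi_1\cdots$, where $\Pi_l$ is a product of at most $4^{-l}k$ accepted
factors. By~\eqref{eq:step},
$$
\bigl\langle|\Pi_l-1|^2\bigr\rangle=2-2\Re\langle\Pi_l\rangle\le2\cdot4^{-l}k\gamma.
$$
Since $|\Pi-1|\le\sum_l|\Pi_l-1|$, Minkowski's inequality gives
$\langle|\Pi-1|^2\rangle\le8k\gamma$. As $|\e(t)-1|\ge4\|t\|$, the lemma follows
from Markov's inequality, with $\vartheta:=k\theta$.
\end{proof}

The next two lemmas will show that our auxiliary polynomial does not vanish on
the whole grid. The first uses the familiar $\mathfrak{sl}_2$ argument for
products of chains (see Proctor~\cite{Pro}).

\begin{lemma}\label{lem:chains}
Let $1\le j<d/2$ and $200d\le p$, and let $J$ be an index set with
$1\le|J|<d/2$. Put
$$
\cA:=\F_p[w_i,a_i:i\in J]/(w_i^p,a_i^p:i\in J),\qquad
\Lambda:=\sum_{i\in J}a_i^jw_i^{d-j}.
$$
Let $\cM$ be a set of monomials that are linearly independent in
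$\cA/\Lambda\cA$ and have all their exponents at most $p/200$. Then the elements
$\Lambda^\beta\mu$ with $\mu\in\cM$ and $0\le\beta\le|J|p/(4d)$ are linearly
independent in $\cA$.
\end{lemma}

\begin{proof}
Put $z_i:=a_i^jw_i^{d-j}$. The monomials in $w_i,a_i$ with exponents less than
$p$ fall into maximal chains $\nu,\nu z_i,\ldots,\nu z_i^{h_i}$, where
$h_i<2p/d$. Hence, as a module over $\F_p[z_i:i\in J]$, the ring $\cA$ is a direct
sum of modules
$$
\F_p[z_i:i\in J]/(z_i^{h_i+1}:i\in J),\qquad\text{with}\quad h:=\sum_{i\in J}h_i<p.
$$
In such a module, say that a monomial of degree $g$ in the $z_i$ has
\emph{height} $h-2g$. Multiplication by $\Lambda$ lowers the height by two. We
claim that it is injective on the span $\cA^+$ of all monomials of positive
height.

It suffices to work in one summand and in one degree. Define a linear map $D$ on
the monomials $z^\gamma=\prod_iz_i^{\gamma_i}$ by
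$$
Dz^\gamma:=\sum_{i\in J}\gamma_i(h_i+1-\gamma_i)\,z^\gamma/z_i.
$$
A direct calculation shows that $D\Lambda-\Lambda D$ multiplies each monomial by
its height. Suppose that $\xi$ has degree $g$ and height $\tau=h-2g>0$, and that
$\Lambda\xi=0$. By induction on $s$,
$$
\Lambda D^s\xi=-s(\tau+s-1)D^{s-1}\xi\qquad(s\ge1).
$$
For $s\le g+1$, both $s$ and $\tau+s-1$ lie between $1$ and $h$, and so are
nonzero in $\F_p$. Since $D^{g+1}\xi=0$, we obtain successively
$D^g\xi=0,\ldots,\xi=0$. This proves the claim.

A monomial $\mu\in\cM$ can be divided by $z_i$ at most $p/(100d)$ times, and it
can be multiplied by $z_i$ at least $0.99\,p/d-1$ times without becoming zero.
Its height therefore exceeds $|J|p/(2d)$, and all the elements
$\Lambda^\beta\mu$ in the statement lie in $\cA^+$. Suppose that
$\sum_{\beta\ge\beta_0}\Lambda^\beta G_\beta=0$, where each $G_\beta$ is a
combination of elements of $\cM$ and $G_{\beta_0}\ne0$. By the claim we may
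cancel $\Lambda$ a total of $\beta_0$ times. This gives
$G_{\beta_0}\in\Lambda\cA$, contrary to the hypothesis on $\cM$.
\end{proof}

The second lemma rests, as in Heath-Brown and Konyagin~\cite{HBK}, on the fact
that a polynomial of degree less than $p$ with few terms cannot vanish to high
order at $1$.

\begin{lemma}\label{lem:sparse}
Let $1\le d,L<p$, $K\ge1$ and $b\in\F_p^*$. The monomials $X^uy^vw^h$ with
$u\ge0$, $0\le v<p$ and $0\le h<L$ are linearly independent in
$$
\F_p[X,y,w]/\bigl(w^p-X^{Kp},\,(y-bw^d)^L\bigr).
$$
\end{lemma}

\begin{proof}
The ideal is homogeneous if $X,w,y$ are given the degrees $1,K,dK$. So we need
only consider monomials of one fixed degree, and these are determined by the
pair $(v,h)$. Map the ring to $\F_p[w,z]/(w^p-1,(z-1)^L)$ by $X\mapsto1$,
$w\mapsto w$ and $y\mapsto bw^dz$. Our monomial becomes $b^vz^vw^{h+dv}$.

For a given residue of $h+dv$ modulo $p$ there are at most $L$ pairs $(v,h)$, and
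their first entries are distinct. The corresponding powers $z^v$ are independent
modulo $(z-1)^L$, because the matrix with entries $\binom vl$, $0\le l<L$, is
equivalent to a Vandermonde matrix with distinct nodes.
\end{proof}

\subsection{The auxiliary polynomial}

\begin{proposition}\label{prop:main}
Let $f\in\F_p[X]$ have degree $d\ge1$, let $K\ge16\log p$ be an integer, and put
$$
r:=\lceil3200K^2d^2/p\rceil,\qquad L:=\lfloor p/100\rfloor.
$$
Let $I$ be the disjoint union of $I_0:=\{0\}$ and sets $I_1,\ldots,I_r$ with
$|I_j|=\lceil r/j\rceil$, and suppose that $k:=|I|\le d/2$. Let $g_0\in\F_p[X]$ be
monic of degree $K$, and let $g_i\in\F_p[X]$ have degree less than $K$ for
$i\ne0$. Then, for any set $V$ of $L$ consecutive residues, there are
$\alpha_i,s_i\in\F_p$ with $\alpha_0=0$ such that the polynomial
\begin{equation}\label{eq:F}
F(X):=\sum_{i\in I}f\bigl(g_i(X)+\alpha_iX+s_i\bigr)
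\end{equation}
satisfies $F(x)\in V$ for fewer than $p/2$ elements $x\in\F_p$.
\end{proposition}

\begin{proof}
Suppose, to the contrary, that every polynomial~\eqref{eq:F} takes a value in $V$
at $p/2$ or more points. Let $b$ be the leading coefficient of $f$, and put
$M:=8dK$. The hypothesis on $k$ implies that
$$
r<d/2\qquad\text{and}\qquad p>6400K^2d.
$$

\medskip\noindent\emph{Step 1: The generic member of the family.}
Let $R$ be the polynomial ring over $\F_p$ in the variables $X$, $w_i$ $(i\in I)$
and $a_i$ $(i\ne0)$, and put $a_0:=0$. Define $Y_j\in R$ by
\begin{equation}\label{eq:Y}
\sum_{j\ge0}Y_jT^j:=\sum_{i\in I}f\bigl(w_i-a_iT+g_i(X-T)-g_i(X)\bigr).
\end{equation}
Each choice of $\alpha_i,s_i$ as in~\eqref{eq:F} and of $t\in\{0,\ldots,L-1\}$
defines a \emph{specialization} $\sigma:R[y]\to\F_p[X]$, which fixes $X$ and
sends
$$
a_i\mapsto\alpha_i,\qquad w_i\mapsto g_i(X)+\alpha_iX+s_i,\qquad y\mapsto F(X)+t.
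$$
By~\eqref{eq:Y} we have
\begin{equation}\label{eq:Taylor}
\sum_{j\ge0}\sigma(Y_j)T^j=F(X-T).
\end{equation}
Every specialization annihilates the ideal $\cI\subset R$ generated by the
polynomials $a_i^p-a_i$ and
$$
P_i:=w_i^p-w_i-g_i(X)^p+g_i(X)-a_i(X^p-X).
$$
It also annihilates $P:=\prod_{t=0}^{L-1}(y-Y_0-t)$.

\medskip\noindent\emph{Step 2: Initial forms.}
Give the variables the positive weights $\omega(X):=1$, $\omega(y):=dK$ and, for
$i\in I_l$,
$$
\omega(w_i):=K-l^2/d^3,\qquad\omega(a_i):=\omega(w_i)-1+2l/d^2.
$$
For a nonzero polynomial $G$, let $\omega(G)$ be the largest weight of its terms,
and let $\ini(G)$ be the sum of the terms of that weight. We claim that
\begin{equation}\label{eq:inY}
\ini(Y_0)=bw_0^d,\qquad
\ini(Y_j)=(-1)^j\binom djb\,\Lambda_j\quad(1\le j\le r),
\end{equation}
where
$$
\Lambda_j:=\sum_{i\in I_j}a_i^jw_i^{d-j}.
$$

Let $0\le j\le r$. The terms of $Y_j$ that come from $i=0$ have weight at most
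$dK-j$. For $i\in I_l$ with $l\ge1$, the term $(-1)^j\binom djb\,a_i^jw_i^{d-j}$ has
weight
$$
dK-j+\frac{j^2-(j-l)^2}{d^2}.
$$
Any other term that comes from this $i$ involves either a lower coefficient of
$f$ or a term of $g_i(X-T)-g_i(X)$, and it has degree at most $j$ in $a_i$. Its
weight is therefore at most $dK-j-1+2lj/d^2<dK-j$. This proves~\eqref{eq:inY}.

Since $\omega(w_i)>K-\frac12$ and $\omega(a_i)<K<p$, we also have
\begin{equation}\label{eq:inP}
\ini(P)=(y-bw_0^d)^L,\qquad\ini(P_0)=w_0^p-X^{Kp},\qquad\ini(P_i)=w_i^p\quad(i\ne0).
\end{equation}

\medskip\noindent\emph{Step 3: A filtration.}
A \emph{word} is a formal product $Y_1^{\beta_1}\cdots Y_r^{\beta_r}\mu$, where $\mu$
is a monomial in the $w_i$ and $a_i$. Its \emph{cost} is the sum of the costs of
its letters, which are
$$
\cost(Y_j):=j\quad(1\le j\le r),\qquad\cost(w_i):=\frac r{2d},\qquad
\cost(a_i):=\frac12+\frac r{2d}.
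$$
For $N\in\R$, let $\cF(N)$ be the $\F_p[X]$-submodule of $R/\cI$ generated by the
words of cost at most $N$.

For every $j\ge1$, the monomials in the $w_i$ and $a_i$ that occur in $Y_j$ have
total degree at most $d$, and degree at most $j$ in the $a_i$. They therefore
have cost at most $(j+r)/2$, and this is less than $j$ when $j>r$. It follows
that
\begin{equation}\label{eq:filt}
Y_j\,\cF(N)\subseteq\cF(N+j)\qquad\text{for all }j\ge1.
\end{equation}

For $1\le j\le r$, let $\cA_j$ be the ring of Lemma~\ref{lem:chains} with $J=I_j$.
Let $\cM_j$ be a monomial basis of $\cA_j/\Lambda_j\cA_j$ that is closed under
taking divisors; the standard monomials for any monomial order will do. Call a
word \emph{standard} if its monomial part is $w_0^h\mu_1\cdots\mu_r$ with $h\ge0$
and $\mu_j\in\cM_j$. Divisors of standard words are standard. Let $\cB(N)$ be the
finite set of standard words of cost at most $N$. We claim that
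\begin{equation}\label{eq:span}
\cB(N)\text{ generates the $\F_p[X]$-module }\cF(N).
\end{equation}

Consider a word of cost at most $N$ with monomial part $\mu$. We use induction on
$\omega(\mu)$. The polynomials $\Lambda_j$, $w_i^p$ and $a_i^p$ $(i\ne0)$ are
homogeneous for both weight and cost. Hence $\mu$ is an $\F_p$-linear combination
of standard monomials and of products $\nu G$, where $\nu$ is a monomial and $G$
is one of these polynomials, all of the same weight and cost as $\mu$.

It is thus enough to show that each $G$ is congruent modulo $\cI$ to an
$\F_p[X]$-linear combination of words of cost at most $\cost(G)$ whose monomial
parts have weight less than $\omega(G)$. For $G=a_i^p$ this is clear. For
$G=w_i^p$ it follows from $P_i\in\cI$, since $\cost(a_i)<1<\cost(w_i^p)$. Finally,
$G=\Lambda_j$ has cost $(j+r)/2\ge j$, and~\eqref{eq:inY} expresses it in terms of
the word $Y_j$ and the terms of $Y_j-\ini(Y_j)$. This proves~\eqref{eq:span}.

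\medskip\noindent\emph{Step 4: The choice of $N$.}
Call a standard word \emph{good} if no letter, counted with its multiplicity,
contributes more than $KM$ to the cost. By the choice of $r$, in a good word
\begin{equation}\label{eq:good1}
\text{the exponents of $w_i$ and $a_i$ are at most }\frac{2KMd}r\le\frac p{200},
\end{equation}
and the exponent $\beta_j$ of $Y_j$ satisfies
\begin{equation}\label{eq:good2}
\beta_j\le\frac{KM}j\le\frac{|I_j|\,p}{400d}.
\end{equation}
Let $\cB^*(N)$ be the set of good words of cost at most $N$.

Let $Z$ be the sum of $e^{-\cost(B)/M}$ over all standard words $B$, and let $Z^*$
be the same sum over the good words. Since divisors of standard words are
standard, the words in which a given letter contributes more than $KM$ account
for at most $e^{-K}Z$. There are fewer than $p$ letters, so $Z^*\ge Z/2$. Hence
$$
\int_{-\infty}^\infty\bigl(6|\cB^*(N)|-|\cB(N+M)|\bigr)e^{-N/M}\,dN=M(6Z^*-eZ)>0.
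$$
We may therefore fix $N$ such that
\begin{equation}\label{eq:N}
|\cB(N+M)|<6\,|\cB^*(N)|.
\end{equation}

\medskip\noindent\emph{Step 5: The construction.}
Consider
\begin{equation}\label{eq:Q}
Q:=\sum_{0\le u<dKp}\ \sum_{0\le v<p}\ \sum_{B\in\cB^*(N)}c_{u,v,B}\,X^uy^vB\in R[y],
\end{equation}
with $dKp^2|\cB^*(N)|$ unknown coefficients $c_{u,v,B}\in\F_p$. Put
$V':=V+\{0,\ldots,L-1\}$, so that $|V'|\le p/50$. For $x\in\F_p$ and $z\in V'$,
substitute
$$
y=z-\sum_{j\ge1}Y_j(X-x)^j
$$
into $Q$ and expand. Discard every term that contains a product
$Y_{j_1}\cdots Y_{j_l}(X-x)^{j_1+\cdots+j_l}$ from this expansion with
$j_1+\cdots+j_l\ge M$, and call the result $Q_{x,z}$. It depends linearly on the
unknowns, and by~\eqref{eq:filt} its class modulo $\cI$ lies in $\cF(N+M)$. We
require that
\begin{equation}\label{eq:cond}
Q_{x,z}\bmod\cI\ \in\ (X-x)^M\cF(N+M)\qquad(x\in\F_p,~z\in V').
\end{equation}
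By~\eqref{eq:span} and~\eqref{eq:N}, the number of linear conditions imposed is
at most
$$
p\cdot\frac p{50}\cdot M\,|\cB(N+M)|<\frac{48}{50}\,dKp^2|\cB^*(N)|.
$$
So we can fix coefficients, not all zero, for which~\eqref{eq:cond} holds.

\medskip\noindent\emph{Step 6: Every specialization annihilates $Q$.}
Let $\sigma$ be a specialization. By~\eqref{eq:Taylor}, each $\sigma(Y_j)$ has
degree at most $dK$. Hence, for a good word $B$,~\eqref{eq:good1}
and~\eqref{eq:good2} give
$$
\deg\sigma(B)\le dK\cdot\frac{kp}{400d}+K\cdot\frac{kp}{200}<dKp.
$$
It follows that $\deg\sigma(Q)<3dKp<Mp/2$.

Suppose that $F(x)\in V$, and put $z:=F(x)+t\in V'$. Taking $T=X-x$
in~\eqref{eq:Taylor}, we find that
$$
\sigma(y)=z-\sum_{j\ge1}\sigma(Y_j)(X-x)^j.
$$
Therefore $\sigma(Q)\equiv\sigma(Q_{x,z})\equiv0\pmod{(X-x)^M}$,
by~\eqref{eq:cond}. By assumption there are at least $p/2$ such points $x$, and
so $\sigma(Q)=0$.

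\medskip\noindent\emph{Step 7: The contradiction.}
Divide $Q$ with remainder by $P$ as a polynomial in $y$, then by each $P_i$ as a
polynomial in $w_i$, and then by each $a_i^p-a_i$. By~\eqref{eq:inP}, no term of
weight greater than $\omega(Q)$ arises in the process. The remainder has degree
less than $L$ in $y$, and degree less than $p$ in each $w_i$ and $a_i$. By
Step~6 it is annihilated by every specialization. Varying first $t$, then the
$s_i$, and then the $\alpha_i$, we see that it is zero.

Thus $Q$ is a sum of multiples of $P$, $P_i$ and $a_i^p-a_i$, each of weight at
most $\omega(Q)$. It follows that either $Q=0$ or $\ini(Q)\in\cJ$, where $\cJ$ is
the ideal generated by the $a_i^p$ and the forms in~\eqref{eq:inP}.

On the other hand,
$$
R[y]/\cJ=\cA_0\otimes\cA_1\otimes\cdots\otimes\cA_r,
$$
where $\cA_0$ is the ring of Lemma~\ref{lem:sparse} with $w=w_0$.
By~\eqref{eq:inY}, the initial form of a term $X^uy^vB$ of~\eqref{eq:Q} is a
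nonzero constant multiple of
$$
X^uy^vw_0^h\prod_{j=1}^r\Lambda_j^{\beta_j}\mu_j\qquad(\mu_j\in\cM_j).
$$
Here $h\le p/200<L$. In view of~\eqref{eq:good1} and~\eqref{eq:good2},
Lemmas~\ref{lem:chains} and~\ref{lem:sparse} show that these products, indexed by
$(u,v,B)$, are linearly independent modulo $\cJ$. Among the terms of~\eqref{eq:Q}
with nonzero coefficient, take those of largest weight. The sum of their initial
forms does not lie in $\cJ$. In particular it is nonzero, so $Q\ne0$ and this sum
is $\ini(Q)$. This contradiction proves the proposition.
\end{proof}

\subsection{Prime moduli}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Let $d:=\deg f$ and $|S(f,p)|=(1-\eps)p$. We take $c_2$ small, which forces $p$ to
be large. If $d\le\frac12p^{1/2}$, the Weil bound gives $\eps\ge\frac12$. Suppose
then that $d>\frac12p^{1/2}$.

Let $K$ be the least even integer with $K\ge16\log p$, and define $r$, $L$, $I$
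and $k$ as in Proposition~\ref{prop:main}. Then $r\ll d^2(\log p)^2/p$, and
\begin{equation}\label{eq:k}
k\le1+r(2+\log r)\ll\frac{d^2(\log p)^3}p.
\end{equation}
If $c_2$ is small enough, we therefore have $k\le d/2$ and
$6kK/p\le\frac12\cdot10^{-5}$.

Apply Lemma~\ref{lem:random} with $\cH_0:=\{X^K+s:s\in\F_p\}$ and, for $i\ne0$,
with $\cH_i:=\{\alpha X+s:\alpha,s\in\F_p\}$. Put $g_0:=X^K+u_0$, and $g_i:=u_i$ for
$i\ne0$. If $k\gamma\le10^{-5}$, the residues $z$ with
$\|z/p-\vartheta\|\le\sqrt{k\gamma}$ lie in a set $V$ of $L$ consecutive residues.
Every polynomial~\eqref{eq:F} then takes a value in $V$ at $p/2$ or more points,
contrary to Proposition~\ref{prop:main}. Hence $k(4\eps+6K/p)>10^{-5}$, so that
$\eps\gg1/k$. The theorem now follows from~\eqref{eq:k}.
\end{proof}

\subsection{General moduli}

The Chinese Remainder Theorem gives
\begin{equation}\label{eq:CRT}
H_n(q)\le\prod_{p^m\|q}H_n(p^m).
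\end{equation}
For small primes we use the results of Cochrane~\cite{Coch}, who shows that
$H_n(p^m)\le2.815$ for every prime power, and that
$H_n(p^m)\le p^{2/(p+1)+1/p}$ when $5\le p\le2n-1$. (He takes the degree to be
exactly $n$, which is no restriction, since a multiple of $p^mX^n$ may be added to
$f$.) For the other primes we use a classical reduction (see~\cite{Hua,Nec}),
whose short proof we include.

\begin{lemma}\label{lem:powers}
If $n\ge3$ and $p\ge\max\{2n,11\}$, then $H_n(p^m)\le\max\{1,H_n(p)\}$ for all
$m\ge1$.
\end{lemma}

\begin{proof}
Put $C:=\max\{1,H_n(p)\}$. We use induction on $m$, and we may suppose that
$m\ge2$. Let $f$ be primitive of degree at most $n$, and let $S_\alpha$ be the part
of $S(f,p^m)$ with $x\equiv\alpha\pmod p$. Shifting $x$ by multiples of $p^{m-1}$
shows that $S_\alpha=0$ unless $\alpha$ is a root of $f'$ modulo $p$.

Let $\alpha$ be such a root, of multiplicity $\nu_\alpha$. By Taylor's formula,
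$f(\alpha+pX)-f(\alpha)=p^sf_\alpha(X)$, where $f_\alpha$ is primitive and
$2\le s\le\nu_\alpha+1$. Thus $|S_\alpha|$ equals $p^{s-1}|S(f_\alpha,p^{m-s})|$ if
$m>s$, and $p^{m-1}$ if $m\le s$. In either case,
$$
|S_\alpha|\le C\,\phi(\nu_\alpha)\,p^{m(1-1/n)},\qquad\text{where}\quad
\phi(\nu):=p^{(\nu+1)/n-1}.
$$
The hypothesis on $p$ implies that $p\ge(n-1)^{n/(n-2)}$, that is,
$\phi(1)\le1/(n-1)$. Also $\phi(n-1)=1$. By convexity, $\phi(\nu)\le\nu/(n-1)$ for
$1\le\nu\le n-1$. Since $\sum_\alpha\nu_\alpha\le n-1$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\Omega:=c\,n(\log n)^4$, where $c$ is a large absolute constant. We first show
that $H_n(p)\le1$ for $p>\Omega$. If $p>n^6$, the Weil bound gives
$|S(f,p)|\le p^{2/3}\le p^{1-1/n}$. If $\Omega<p\le n^6$, then $n$ is large and
$\log p\le6\log n$. For large $c$, Theorem~\ref{thm:prime} therefore applies, with
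$\delta\ge(\log p)/n$. Hence
$$
|S(f,p)|\le p\left(1-\frac{\log p}n\right)\le p^{1-1/n}.
$$
Together with Lemma~\ref{lem:powers} and~\eqref{eq:CRT}, this proves the second
assertion.

For $\max\{2n,11\}\le p\le\Omega$, Lemma~\ref{lem:powers} and the trivial bound give
$H_n(p^m)\le p^{1/n}$. Using Cochrane's bounds for the remaining primes, and then
the estimates of Mertens and Chebyshev, we obtain
$$
\log H(n)\le4\log3+\sum_{p<2n}\frac{3\log p}p+\frac1n\sum_{p\le\Omega}\log p
\ll(\log n)^4.
$$
This proves the first assertion.
\end{proof}

\section{Further results and conjectures}\label{sec:further}

The threshold in the second part of Theorem~\ref{thm:main} is best possible apart
from the logarithmic factor. To see this, let $n$ be large, let $n<p\le2n+1$, and
take $f:=X^{(p-1)/2}$, as in~\cite[\S3]{BS}. Then
$$
S(f,p)=1+(p-1)\cos(2\pi/p)\ge p\,(1-2\pi^2/p^2)>p^{1-1/n}.
$$

Theorem~\ref{thm:prime} also applies to Waring's problem with polynomial
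summands. The Cauchy--Davenport theorem shows that every residue is a sum of about
$2n$ values of nonconstant polynomials of degree at most $n<p$;
see~\cite[\S4]{CKOSW}. When $n$ is well below $p$, far fewer summands suffice, and
one even has an asymptotic formula.

\begin{corollary}
There is an absolute constant $c_3$ with the following property. Let
$p^{1/2}\le n\le c_2\,p/(\log p)^3$ and $s\ge c_3n^2(\log p)^4/p$, and let
$f_1,\ldots,f_s\in\F_p[X]$ be nonconstant and of degree at most $n$. Then, for every
$a\in\F_p$, the number of solutions of
$$
f_1(x_1)+\cdots+f_s(x_s)=a\qquad(x_1,\ldots,x_s\in\F_p)
$$
differs from $p^{s-1}$ by at most $p^{s-2}$.
\end{corollary}

\begin{proof}
By the orthogonality of additive characters and Theorem~\ref{thm:prime}, the
difference is at most $(1-\delta)^sp^s$. If $c_3$ is large, then
$s\delta\ge2\log p$.
\end{proof}

We have not determined the exact order of $\log H(n)$, which lies between $\log n$
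and $(\log n)^4$. The three logarithms in Theorem~\ref{thm:prime} come from the
degree of the polynomials in Lemma~\ref{lem:random}, from the definition of a good
word, and from the harmonic sum in~\eqref{eq:k}. If they could be removed, both
from $\delta$ and from the range of $n$, then our proof of Theorem~\ref{thm:main}
would establish the following.

\begin{conj}
We have $H(n)\le n^{O(1)}$.
\end{conj}

Finally, the saving in Theorem~\ref{thm:prime} tends to zero outside the Weil
range, so the theorem does not give $S(f,p)=o(p)$ there. We expect much more to be
true.

\begin{conj}
For every fixed $\eta>0$, we have $S(f,p)=o(p)$ as $p\to\infty$, uniformly over all
$f\in\F_p[X]$ with $1\le\deg f\le p^{1-\eta}$.
\end{conj}

\end{document}
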